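\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newcommand{\enp}{\hfill$\blacksquare$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ao}{\tilde{\mathfrak A}_0}
\newcommand{\B}{\mathfrak B}
\newcommand{\q}{\mathcal Q_{\hbar}}
\newcommand{\CW}{\mathcal W}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Strict quantization of tame Poisson manifolds to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
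A strict quantization realizes a star product if the product of two quantized observables has that star product as its asymptotic expansion, to all orders in $\hbar$ and in the $C^*$-norm. We call a Poisson tensor $\pi$ tame if there is a smooth endomorphism $J$ of the cotangent bundle with $2|\pi(\alpha,\beta)|\le\pi(\alpha,J\alpha)+\pi(\beta,J\beta)$. All symplectic, all regular, and all semipositive K\"ahler--Poisson structures are tame, and the rank of a tame tensor may drop on an arbitrary closed set.

We prove that Kontsevich's star product on a tame Poisson manifold is realized by a strict quantization, provided that the regular leaves obeying a Bohr--Sommerfeld rule on two-spheres become dense as $\hbar\to0$. No compactness, analyticity or integrability is assumed. The result passes to quotients by proper actions of arbitrary Lie groups, which include the duals of all Lie algebras and their transversal slices. The proof carries the star product to the leaves through a finite chain of metrics of bounded geometry, and represents it there by coherent states.
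\end{abstract}

\section{Introduction}
Is the formal quantization of a Poisson manifold the asymptotic expansion of a quantization by operators? This paper gives a positive answer for a large class of singular Poisson manifolds. It draws on three bodies of work.

The first is formal deformation theory. Kontsevich \cite{Kon} attached a star product to every Poisson manifold, and this product can be written covariantly once a connection is chosen \cite{CFT,Dol,ACG}. It is a formal power series, and it comes with neither a Hilbert space nor a norm.

The second is $C^*$-algebraic quantization, which was initiated by Rieffel \cite{Rie1}. We use the formulation of Landsman \cite{Lan}, who quantized the integral coadjoint orbits of compact groups by coherent states. The axioms of that theory involve only the first order in $\hbar$. Li \cite{Li} showed that first-order axioms can be met even by brackets violating the Jacobi identity, whereas Hawkins \cite{Haw1} found that at second order an obstruction appears already for the two-sphere. The link with Kontsevich's theorem must therefore be sought in the higher orders.

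Expansions to all orders in operator norm are known for compact K\"ahler manifolds \cite{BMS} and compact symplectic manifolds \cite{Fed,BU,MM}, under integrality conditions. They are also known for non-compact symplectic manifolds whose geometry is controlled at infinity \cite{KMM,Kor,ILMM}; see also \cite{NNP}. Degenerate Poisson structures have been treated when they come from an action of $\R^d$ \cite{Rie2}, from a Lie groupoid \cite{LR}, or from a symplectic Lie algebroid \cite{CLM}; the general groupoid programme is described in \cite{Haw2}. In these cases a group or groupoid which accounts for the singularities is part of the data.

The third ingredient comes from analysis. A non-negative function with bounded second derivatives satisfies Glaeser's inequality $|dF|\le C\sqrt F$ \cite{Gla}. Fefferman and Phong \cite{FP} built on this an induction in which one rescales, splits off a variable, and starts again. We run such an induction on a Poisson tensor, with Weinstein's splitting theorem \cite{Wei} as the splitting step.

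The positivity which makes this possible is what we call tameness. Our main result, Theorem~\ref{main}, states that Kontsevich's star product on a tame Poisson manifold, and its restriction to the invariants of any proper group action, is the expansion in norm of a strict quantization. The only further hypothesis is a Bohr--Sommerfeld condition, which is void if the regular leaves have no second homotopy. To our knowledge this is the first such theorem that imposes no structure on the singular set. We do not settle the question for all Poisson manifolds; the limits of the method are indicated at the end.

The difficulty is the following. One would like to quantize each regular leaf and take a direct sum. But a leaf may come arbitrarily close to the singular set, and Kontsevich's product differentiates in directions transverse to the leaves. The equivalence which makes it tangential blows up at the singular set, while an estimate in norm has to be uniform there. We factor this equivalence into finitely many steps, each of which is bounded for a metric of its own.

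Section 2 fixes the notion of quantization and the notion of boundedness. Section 3 represents Fedosov algebras by coherent states, and is independent of the rest. Section 4 recalls the covariant form of Kontsevich's product and derives the properties we need. Section 5 introduces tame Poisson manifolds and contains the two theorems of the paper.

\section{On quantization to all orders}
Let $M$ be a locally compact Hausdorff space, and let $\Ao$ be a dense $^*$-subalgebra of $C_0(M)$ with a real Poisson bracket. The basic example is $C_c^\infty(M)$ for a Poisson manifold $M$. A Hermitian star product is an associative product
\begin{equation}\label{star}
f\star g=\sum_{r\ge0}(-i\hbar)^rC_r(f,g)
\end{equation}
on $\Ao[[\hbar]]$ with $C_0(f,g)=fg$, $C_1(f,g)-C_1(g,f)=\{f,g\}$, and $(f\star g)^*=g^*\star f^*$. Throughout, $I$ consists of $0$ and a sequence of positive numbers tending to $0$.

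\begin{Definition}\label{defreal}
A realization of $\star$ on $I$ is a family of linear maps $\q$, $\hbar\in I\setminus\{0\}$, from $\Ao$ to the bounded operators on Hilbert spaces $\mathcal H_\hbar$, such that for all $f,g\in\Ao$ and all $m\ge1$
\begin{gather}
\q(f^*)=\q(f)^*,\label{real}\\
\Big\|\q(f)\q(g)-\sum_{r<m}(-i\hbar)^r\q(C_r(f,g))\Big\|=O(\hbar^m),\label{exp}\\
\lim_{\hbar\to0}\|\q(f)\|=\|f\|_\infty.\label{norm}
\end{gather}
\end{Definition}

\begin{Proposition}\label{strict}
A realization defines a strict quantization in the sense of \cite{Lan}. That is, let $\mathfrak A_\hbar$ be the $C^*$-algebra generated by $\q(\Ao)$, and put $\mathfrak A_0=C_0(M)$ and $\mathcal Q_0(f)=f$. Then the $\mathfrak A_\hbar$ form a continuous field over $I$ in which the maps $\hbar\mapsto\q(f)$ are continuous cross-sections, and
$\|\frac i\hbar[\q(f),\q(g)]-\q(\{f,g\})\|\to0$.
\end{Proposition}

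Let $P$ be a non-commutative polynomial without constant term. By (\ref{exp}) with $m=1$ and (\ref{norm}), the norm of $P(\q(f_1),\dots,\q(f_k))$ tends to $\|P(f_1,\dots,f_k)\|_\infty$. The other points of $I$ are isolated, so these cross-sections generate a continuous field by \cite[Lemma 2]{Lan}. The last claim follows from (\ref{exp}) with $m=2$. \enp

Our estimates will be uniform over compact parts of a phase space, on manifolds which are themselves far from compact. The function $\tau$ in the next definition keeps track of this. The reader who is interested only in compact phase spaces may take $\tau=0$.

\begin{Definition}\label{defunif}
Let $(U,h)$ be a Riemannian manifold, with any number of components, and let $\tau\ge0$ be a smooth function on $U$. We call $(U,h,\tau)$ uniform if for each $R$ there are $r>0$ and, for every $x$ with $\tau(x)\le R$, a chart centred at $x$ onto the ball of radius $r$, such that in these charts $h$, $h^{-1}$, $\tau$ and their derivatives of each order are bounded independently of $x$.

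A function, tensor, connection or differential operator is called bounded if for each $R$ its coefficients in these charts obey bounds of the same kind. A formal series is bounded if each of its coefficients is.
\end{Definition}

Thus boundedness always includes all derivatives. It does not depend on the charts: a tensor is bounded iff each of its Levi-Civita derivatives has bounded norm on each set $\{\tau\le R\}$, and a connection is bounded iff its difference from the Levi-Civita connection is. When several metrics are present we write `$h$-bounded'. The word `uniformly', and all constants $c,C$, refer to estimates on a set $\{\tau\le R\}$, and may depend on $R$.

If each point of $U$ is given a neighbourhood of uniform size, there is a subordinate partition of unity whose members are uniformly bounded and have supports of uniformly finite multiplicity. One applies the usual construction with maximal separated nets \cite{Shu} to the shells $\{k\le\tau\le k+2\}$, and multiplies by a partition of unity in the variable $\tau$.

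\section{Coherent states and Fedosov connections}
Let $(X,h,\tau)$ be uniform, of dimension $2n$, with a symplectic form $\omega$ such that $\omega$ and $\omega^{-1}$ are bounded. Polar decomposition gives a bounded compatible almost complex structure. We replace $h$ by the associated metric, which does not change the meaning of boundedness, and we choose a bounded unitary connection $\nabla^u$ on $TX$.

The Weyl bundle $\CW$ has as its fibre at $x$ the formal series in $\hbar$ and $y\in T_xX$, with the Moyal product \cite{Fed}. By a bounded Fedosov connection we mean a flat connection
\[
D=\nabla^u+\frac i\hbar\ad\gamma
\]
on $\CW$, where $\gamma$ is a real bounded $\CW$-valued one-form vanishing at $y=0$, whose part linear in $y$ and free of $\hbar$ contributes $-dx\cdot\partial/\partial y$ to $D$. Write $(\nabla^u)^2=\frac i\hbar\ad\varrho$, with $\varrho$ quadratic in $y$. Flatness means that the Weyl curvature
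\[
\Omega=\varrho+\nabla^u\gamma+\frac i\hbar\,\gamma\wedge\gamma=\sum_{r\ge0}\hbar^r\Omega_r
\]
is independent of $y$. The $\Omega_r$ are then bounded closed real two-forms, and $\Omega_0=\pm\omega$. This sign and the similar ones below depend on conventions, and play no role.

A \emph{symbol} is a bounded $D$-flat section $a$ supported in some set $\{\tau\le R\}$. We write $a_0$ for its value at $y=0$, $\hbar=0$. Let $X_\hbar$ be the union of those components of $X$ on which the class $[\omega]/2\pi\hbar+c_1(TX)/2$ has integral periods.

\begin{Proposition}\label{coh}
Suppose that $\Omega_r$ is exact for all $r\ge1$. Then there are Hermitian line bundles $\CL_\hbar$ over $X_\hbar$ and, for each symbol $a$, operators $\Op(a)$ on $L^2(X_\hbar,\CL_\hbar)$ of norm $O(1)$, with the following properties. Up to errors of norm $O(\hbar^\infty)$, the map $\Op$ is a $\C[\hbar]$-linear $^*$-homomorphism. Moreover,
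\begin{equation}\label{lower}
\|\Op(a)\|\ge\sup_{X_\hbar}|a_0|-O(\hbar^{1/2}).
\end{equation}
\end{Proposition}

For compact $X$ this is a form of Fedosov's asymptotic operator representation \cite{Fed}. The argument below uses Gaussian kernels near the diagonal, as in \cite{MM}, and the action of $D$ on a bundle of Hilbert spaces, cf.\ \cite{Nol}. It needs no spectral gap, and $1/\hbar$ need not be an integer. We divide it into five steps.

\medskip\noindent\emph{1. A flat Fock bundle.}
Put $\ep=\hbar^{1/2}$ and $y=\ep\eta$. The polynomials in $\eta\in T_xX$, with the Moyal product for Planck's constant $1$, form a $^*$-algebra $\CP_x$, and $\CW_x\subset\CP_x[[\ep]]$. In this proof we allow symbols to take values in $\CP[[\ep]]$. The $\ep^0$-term of such a symbol is independent of $\eta$ by flatness, and we still call it $a_0$.

The algebra $\CP_x$ acts on the Schwartz vectors of the Fock space $\CF_x$ of $T_xX$. Let $e$ be the vacuum vector. The connection $\nabla^u$ lifts to $\CF$ in such a way that $e$ is parallel. This lift uses normal ordering, so its curvature is $\frac i\hbar\varrho\pm\frac i2\rho$, where the bounded closed form $\rho$ represents $2\pi c_1(TX)$. Hence $\nabla^u+\frac i\hbar\gamma$ is a formally unitary connection on $\CF$ with scalar curvature $i\theta$, where $\theta=\Omega/\hbar\pm\rho/2$.

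Truncate the series $\theta$ at an order which tends to infinity as $\hbar\to0$. If it does so slowly enough, the resulting closed form $\theta_\hbar$ has $\theta$ as its asymptotic expansion, uniformly and with all derivatives. By our hypothesis, $\theta_\hbar/2\pi$ has integral periods on $X_\hbar$. Let $\CL_\hbar$ be a Hermitian line bundle with a unitary connection of curvature $-i\theta_\hbar$. The tensor product connection on $\CF\otimes\CL_\hbar$ is then flat to all orders in $\ep$.

\medskip\noindent\emph{2. Coherent states.}
Fix $x$. Trivialize $TX$, $\CF$ and $\CL_\hbar$ near $x$ by parallel transport along the geodesics through $x$, using $\nabla^u$ and the connection of $\CL_\hbar$. We call this the gauge at $x$. Pull the connection form of $\CF\otimes\CL_\hbar$ back under $v\mapsto\exp_x(\ep v)$ and expand in $\ep$. The result is a flat formal connection
\[
d+B,\qquad B=\sum_{m\ge0}\ep^mB_m,
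\]
on $T_xX$, where each $B_m$ is a skew-adjoint $\CP_x$-valued one-form with polynomial coefficients. No negative powers occur. Indeed, $\gamma/\hbar$ is $O(\ep^{-1})$ and gains a factor $\ep$ under pull-back, while a connection form in the radial gauge gains a factor $\ep^2$.

The term $B_0$ comes from the linear part of $\gamma$ and from $\omega_x$. The flat frame of $d+B_0$ consists of the Weyl operators $W(v)$, which translate $\eta$ by $\pm v$ and satisfy
\begin{equation}\label{weyl}
(e,W(v)e)=\exp(-|v|^2/4),\qquad (2\pi)^{-n}\int dv\,[W(v)^*e]=1 .
\end{equation}
Here inner products are linear in the second entry, and $[\psi]$ is the operator $\psi(\psi,\,\cdot\,)$. The equation $(d+B)u=0$, $u(0)=1$, has a unique formal solution
\[
u_x(v)=W(v)\sum_{m\ge0}\ep^mp_m(v),\qquad p_0=1 .
\]
To see this, note that it amounts to $dp_m=-\sum_{l\ge1}W^*B_lW\,p_{m-l}$. By induction the right-hand side is a polynomial one-form with values in $\CP_x$, and it is closed by flatness. So the $p_m$ are $\CP_x$-valued polynomials, whose coefficients are bounded tensors on $X$. The series $u_x(v)$ is unitary, since $B$ is skew-adjoint. Our coherent states are the vectors $e_x(v)=u_x(v)^*e$.

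We need two rules for changing the centre. Put
\[
x'=\exp_x(\ep v),\qquad x''=\exp_x(\ep w)=\exp_{x'}(\ep w').
\]
Then $w'=w-v+O(\ep)$ has an expansion in $\ep$ whose coefficients are polynomials in $v,w$. The gauges at $x$ and $x'$ differ by the holonomies of the geodesic triangle $xx'x''$. These have expansions of the same kind, with an extra factor $\exp(\pm\frac i2\omega(v,w))$ in the case of $\CL_\hbar$. Written in the gauge at $x$ and expanded in $\ep$, a flat section $a$ and the frame at $x'$ satisfy
\begin{equation}\label{centre}
a(x')=u_x(v)\,a(x)\,u_x(v)^*,\qquad u_{x'}(w')=u_x(w)\,u_x(v)^*.
\end{equation}
In the first formula both sides solve $da+[B,a]=0$ and agree at $v=0$. For the second, the equation defining $u_{x'}$ is covariant under changes of gauge and co-ordinates. Hence both sides solve $(d+B)u=0$ in the variable $w$, and both equal $1$ at $w=v$.

\medskip\noindent\emph{3. Kernels.}
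For a symbol $a$ put
\begin{equation}\label{twopoint}
k_{a,x}(v,w)=\big(e_x(v),a(x)e_x(w)\big).
\end{equation}
This is $\exp(-\frac14|v-w|^2\pm\frac i2\omega(v,w))$ times a series in $\ep$ with polynomial coefficients and leading term $a_0(x)$. Define an integral operator $K_a$ on $L^2(X_\hbar,\CL_\hbar)$, with respect to the Liouville measure, as follows. In the gauge at $x$, its kernel $K_a(x,\exp_x\ep w)$ is $(2\pi\hbar)^{-n}k_{a,x}(0,w)$ for $|w|\le|\log\ep|$, the series being truncated at a slowly increasing order. The kernel vanishes at all other pairs of points. This makes sense for small $\hbar$, and for the remaining $\hbar$ we put $K_a=0$.

We claim that in the gauge at $x$
\begin{equation}\label{kernel}
(2\pi\hbar)^nK_a(\exp_x\ep v,\exp_x\ep w)\sim k_{a,x}(v,w),
\end{equation}
uniformly in $x$ and in $|v|,|w|\le3|\log\ep|$. This means that the remainder after the terms of order at most $m$ is $O(\ep^m)$. At the level of formal series, (\ref{centre}) gives
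\[
\big(e,a(x')u_{x'}(w')^*e\big)=\big(e,u_x(v)a(x)u_x(w)^*e\big)=k_{a,x}(v,w).
\]
Here we used that the holonomy of $\nabla^u$ fixes $e$, while that of $\CL_\hbar$ is the factor by which a kernel changes with the gauge. By Taylor's formula each remainder is bounded by $\ep^{m+1}$ times a polynomial in $|v|+|w|$, hence by $C\ep^m$. Finally, the cut-off acts only where $|w'|>|\log\ep|$, and there the Gaussian is $O(\ep^\infty)$. This proves (\ref{kernel}).

By the Schur test, $\|K_a\|=O(1)$. The same test shows that a kernel which is $O(\ep^\infty)$ and is supported within distance $2\ep|\log\ep|$ of the diagonal defines an operator of norm $O(\ep^\infty)$. We write $\equiv$ for equality up to operators of such norm. Clearly $a\mapsto K_a$ is $\C[\ep]$-linear in this sense, and (\ref{twopoint}) and (\ref{kernel}) give $K_a^*\equiv K_{a^*}$.

\medskip\noindent\emph{4. Products.}
Write the Liouville measure at $\exp_x(\ep v)$ as $\hbar^n\mu_x(\ep v)\,dv$, expand $\mu_x$ in $\ep$, and put
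\[
z(x)=(2\pi)^{-n}\int dv\,\mu_x(\ep v)\,[e_x(v)].
\]
If $q$ is a polynomial, the anti-Wick operator $\int dv\,q(v)[W(v)^*e]$ lies in $\CP_x$. Therefore $z$ is a bounded self-adjoint section of $\CP[[\ep]]$, and $z=1+O(\ep)$ by (\ref{weyl}).

The section $z$ is flat. Indeed, (\ref{centre}) shows that $[e_{x'}(w')]=u_x(v)[e_x(w)]u_x(v)^*$. In the integral defining $z(x')$ we change variables from $w'$ to $w$. This is legitimate order by order, since all matrix elements between vectors of $\CP_xe$ are Gaussian integrals. We obtain $z(x')=u_x(v)z(x)u_x(v)^*$, and the derivative of this identity at $v=0$ is $Dz=0$.

Now compute the kernel of $K_aK_b$ at $(x,\exp_x\ep w)$, using (\ref{kernel}) with centre $x$ for both factors. Extending the integration to all $v$ costs $O(\ep^\infty)$. After multiplication by $(2\pi\hbar)^n$ the kernel has the expansion
\[
(2\pi)^{-n}\int dv\,\mu_x(\ep v)\,\big(e,a(x)e_x(v)\big)\big(e_x(v),b(x)e_x(w)\big)=k_{azb,x}(0,w).
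\]
Thus $K_aK_b\equiv K_{azb}$. The binomial series $z^{-1/2}$ is bounded, flat and self-adjoint, so
\[
\Op(a)=K_{z^{-1/2}az^{-1/2}}
\]
satisfies $\Op(a)\Op(b)\equiv\Op(ab)$ and $\Op(a)^*\equiv\Op(a^*)$.

\medskip\noindent\emph{5. The lower bound.}
For $x\in X_\hbar$ let $\psi(\exp_x\ep w)=(2\pi\hbar)^{-n/2}(W(w)^*e,e)$ in the gauge at $x$, cut off at $|w|=|\log\ep|$. By (\ref{weyl}) and (\ref{kernel}) one has $\|\psi\|=1+O(\ep)$ and $(\psi,\Op(a)\psi)=a_0(x)+O(\ep)$, uniformly in $x$. This gives (\ref{lower}). \enp

\section{Kontsevich's star product and connections}
Dolgushev's globalization \cite{Dol} of Kontsevich's formality map \cite{Kon} assigns a star product $\star_\nabla$ of the form (\ref{star}) to each Poisson manifold $(U,\pi)$ with a torsion-free connection $\nabla$. This is what we mean by Kontsevich's star product. We use only the following known properties.
\begin{enumerate}
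\item[(K1)] \emph{Universality} \cite{ACG}. For $r\ge1$, $C_r(f,g)$ is a finite linear combination of complete contractions of $r$ factors $\nabla^a\pi$, of covariant derivatives of the curvature, and of $\nabla^cf$ and $\nabla^dg$, where $c,d\ge1$. The coefficients are real constants, the same for all manifolds. If $\nabla$ is flat and $\nabla\pi=0$, then $\star_\nabla$ is the Moyal product.
\item[(K2)] \emph{Parity}. One has $C_r(g,f)=(-1)^rC_r(f,g)$, so that $\star_\nabla$ is Hermitian. On $\R^d$ this is the symmetry of Kontsevich's weights under reflection of the upper half-plane \cite{CF}. That symmetry makes the formality map intertwine the involution $(-1)^{k-1}$ on $k$-vectors with the signed reversal of arguments of polydifferential operators. The twisting by vector fields and the contracting homotopies in \cite{Dol} commute with both involutions.
\item[(K3)] \emph{Characteristic class} \cite{BDW}. On a symplectic manifold, the Fedosov class of a star product is the inverse of its Kontsevich class. In particular, the Fedosov class of $\star_\nabla$ has no terms beyond the leading one, given by $[\omega]$.
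\end{enumerate}

It is known that $\star_\nabla$ is independent of $\nabla$ up to equivalence \cite{BDW}. We need the equivalence in a form which can be estimated in any chart, and this follows from (K1).

\begin{Lemma}\label{change}
Let $\nabla^0,\nabla^1$ be torsion-free connections on $(U,\pi)$. There is a series $T=1+O(\hbar)$ of real differential operators with $T(f\star_{\nabla^0}g)=Tf\star_{\nabla^1}Tg$. In any chart, its coefficients are universal polynomials in the components of $\pi$, the Christoffel symbols of $\nabla^0$ and $\nabla^1$, and their partial derivatives. In particular, $T$ is bounded for any uniform structure for which $\pi$, $\nabla^0$ and $\nabla^1$ are bounded.
\end{Lemma}

Put $\nabla^t=(1-t)\nabla^0+t\nabla^1$ and $\star_t=\star_{\nabla^t}$. On $U\times\R^2$, with co-ordinates $(s,t)$ on $\R^2$, take the Poisson tensor $\pi+\partial_s\wedge\partial_t$. Take the connection whose Christoffel symbols with all indices along $U$ are those of $\nabla^t$, the others being zero. Let $\hat\star$ be the resulting star product.

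In the contractions of (K1), an upper index $s$ or $t$ can only come from an undifferentiated factor $\partial_s\wedge\partial_t$, which supplies one of each. A lower index $s$ can only sit on one of the two arguments. So if neither argument depends on $s$, no index $s$ or $t$ occurs. The series independent of $s$ therefore form a subalgebra $\mathcal A$, whose product is $\star_t$ for each fixed $t$. If one argument is the function $s$ and the other lies in $\mathcal A$, each term with $r\ge1$ contains exactly one lower index $t$. Hence $\delta=\frac i\hbar[s,\,\cdot\,]_{\hat\star}$ is a real derivation of $\mathcal A$ of the form
\[
\delta=E_t\,\partial_t+D_t,\qquad E_t=1+O(\hbar),\quad D_t=O(\hbar),
\]
where $E_t$ and $D_t$ differentiate along $U$ only.

The function $t$ is central in $\mathcal A$ and acts by pointwise multiplication. Thus $\delta(t)$ is central and invertible, and $E_tf=\delta(tf)-t\,\delta f=\delta(t)\star_tf$. It follows that $\delta(t)^{-1}\star_t\delta=\partial_t+D'_t$ is again a real derivation, where $D'_t=O(\hbar)$ acts along $U$. Solve $\partial_tT_t=-D'_tT_t$, $T_0=1$, order by order in $\hbar$. The kernel of a derivation is a subalgebra, so $T_t$ is a homomorphism from $\star_0$ to $\star_t$. All coefficients met on the way are polynomials in $t$ and in the quantities listed in the lemma. Take $T=T_1$. \enp

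\begin{Lemma}\label{restrict}
Suppose that $\pi$ has constant rank and that $\nabla\pi=0$. Then $\nabla$ induces a connection $\nabla^L$ on each leaf $L$, and $(f\star_\nabla g)|_L=f|_L\star_{\nabla^L}g|_L$.
\end{Lemma}

Choose co-ordinates, tangential and transverse to the leaves, in which $\pi$ is constant. The connection preserves the tangent spaces of the leaves and has no torsion. Hence $\Gamma^k_{ij}=0$ whenever $k$ is transverse and at least one of $i,j$ is tangential.

Expand $C_r(f,g)$ as a sum of complete contractions of $\pi$ and of partial derivatives of $\Gamma$, $f$ and $g$. Give each factor a weight, equal to the number of its transverse lower indices minus the number of its transverse upper indices. The weights in each term add up to zero. On the other hand, a non-vanishing factor has positive weight as soon as it carries a transverse index, and has weight zero otherwise. So only tangential indices contribute, and these give $C_r$ for $(L,\nabla^L)$. \enp

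The link with Section 3 is the standard passage from a star product to its bundle of jets \cite{NT}, carried out with bounds.

\begin{Proposition}\label{fedosov}
Let $X$ be as in Section 3, with a bounded torsion-free connection $\nabla$. There are a bounded Fedosov connection $D$, with $\Omega_r$ exact for $r\ge1$, and a $^*$-isomorphism $\sigma$ from $(C^\infty(X)[[\hbar]],\star_\nabla)$ onto the $D$-flat sections of $\CW$. It is given by bounded differential operators, and $\sigma(f)_0=f$ for $f\in C^\infty(X)$.
\end{Proposition}

Correct the exponential map at $x$ by Moser's method, using the radial homotopy. This gives Darboux charts $\varphi_x$ from a neighbourhood of $0\in T_xX$ to $X$, tangent to the identity, whose jets at $0$ depend smoothly and boundedly on $x$. Let $T_x$ be the equivalence of Lemma~\ref{change} from $\nabla$ to the flat connection of the chart $\varphi_x$. Define $\sigma(f)(x)$ as the Taylor series of $(T_xf)\circ\varphi_x$ at $0$. By (K1), $\sigma$ is a $^*$-homomorphism into the sections of $\CW$.

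Since $T_x=1+O(\hbar)$, the map $\sigma$ identifies the bundle of $\infty$-jets of functions, extended by $\C[[\hbar]]$, with $\CW$. This identification and its inverse have bounded coefficients. The canonical flat connection on jets acts by derivations of $\star_\nabla$, and its flat sections are the jets of functions. Let $D$ be its image on $\CW$.

The difference $D-\nabla^u$ takes values in the real continuous $\C[[\hbar]]$-linear derivations of the fibres. It therefore equals $\frac i\hbar\ad\gamma$ for a unique real $\gamma$ vanishing at $y=0$. The $y$-gradient of $\gamma$ is read off from $Dy$. This shows that $\gamma$ is bounded and has the required linear term. Finally, the class of $\Omega$ is by definition the Fedosov class of $\star_\nabla$, so (K3) gives the exactness of $\Omega_r$ for $r\ge1$. \enp

\section{Quantization of tame Poisson manifolds}
\begin{Definition}\label{deftame}
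A Poisson manifold $(N,\pi)$ is tame if there is a smooth bundle map $J:T^*N\to T^*N$, called a taming map, such that
\begin{equation}\label{tame}
2|\pi(\alpha,\beta)|\le\pi(\alpha,J\alpha)+\pi(\beta,J\beta)\qquad\text{for all }x\in N,\ \alpha,\beta\in T^*_xN.
\end{equation}
\end{Definition}

We do not ask that $J^2=-1$. Condition (\ref{tame}) is convex in $J$, so tameness is a local property. If $J$ is an almost complex structure preserving $\pi$ and $\pi(\alpha,J\alpha)\ge0$, then (\ref{tame}) follows from the Cauchy--Schwarz inequality. Hence all semipositive K\"ahler--Poisson manifolds are tame, as are all symplectic manifolds and, by locality, all regular Poisson manifolds. Tameness is preserved by products, and by multiplication of $\pi$ by a non-negative function as long as the result is Poisson. Already on a surface, the rank may thus drop on any closed set.

The next lemma is the main step. It blows up the metric near the set where the rank is smallest, and it supplies a connection which is bounded both before and after. We write $\pi^j$ for the $j$-th exterior power, with $\pi^0=1$.

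\begin{Lemma}\label{step}
Let $(U,h,\tau)$ be uniform, and let $\pi$ be a bounded Poisson tensor with a bounded taming map. Suppose that $|\pi^j|_h$ is uniformly bounded away from zero. Put $U'=\{\pi^{j+1}\ne0\}$. Then there are a metric $h'$ on $U'$ and a torsion-free connection $\nabla'$ on $U$ with the following properties.
\begin{enumerate}
\item $(U',h',\tau)$ is uniform, and $h$-bounded functions restrict to $h'$-bounded functions.
\item On $U'$ the tensor $\pi$ is $h'$-bounded and has an $h'$-bounded taming map, and $|\pi^{j+1}|_{h'}$ is uniformly bounded away from zero.
\item $\nabla'$ is $h$-bounded on $U$ and $h'$-bounded on $U'$.
\item $\nabla'\pi=0$ on the interior of $U\setminus U'$.
\end{enumerate}
\end{Lemma}

Each point of $U$ is the centre of a box of uniform size, with co-ordinates $(u,y)\in\R^{2j}\times\R^{\dim U-2j}$, in which $h$ and $h^{-1}$ are uniformly bounded with all derivatives, and
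\begin{equation}\label{split}
\pi=\pi_0+\vt(y).
\end{equation}
Here $\pi_0$ is the standard tensor in $u$, and $\vt$ involves only the $y$-directions. This is Weinstein's theorem \cite{Wei}, whose proof is quantitative. If $j\ge1$, two co-ordinates of a uniform chart have a bracket which is bounded away from zero at the centre. Call the first one $u^1$. Straighten its Hamiltonian vector field to find $u^2$ with $\{u^1,u^2\}=1$, and then straighten the two commuting Hamiltonian fields together. This splits off a plane, and the remaining tensor satisfies the lower bound with $j-1$ in place of $j$. Only flows of bounded vector fields and the inverse function theorem are used. We call the result a splitting box.

In a splitting box let $J^y(u,y)$ be the block of $J$ which maps the span of the $dy^a$ to itself. For $\alpha$ in this span, $\pi(\alpha,J\alpha)=\vt(\alpha,J^y\alpha)$. By (\ref{tame}), the functions
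\[
F_\pm=\vt(dy^a,J^ydy^a)+\vt(dy^b,J^ydy^b)\pm2\vt^{ab}
\]
are non-negative. They are at most $C|\vt|$, and have bounded second derivatives. On the concentric box of half the size, Taylor's formula gives $0\le F_\pm-t|dF_\pm|+Ct^2$ for $0\le t\le c$, whence $|dF_\pm|\le C\sqrt{F_\pm}$. Subtracting $F_-$ from $F_+$, we find
\begin{equation}\label{glaeser}
|d\vt|\le C|\vt|^{1/2}
\end{equation}
on the half box.

Put $\lambda=|\pi^{j+1}|_h$. In the expansion of $(\pi_0+\vt)^{j+1}$ every term contains $\vt$, and the term $(j+1)\pi_0^j\wedge\vt$ is the only one of its bidegree. Hence $c|\vt|\le\lambda\le C|\vt|$. Define $h'$ on $U'$ through its dual norm,
\begin{equation}\label{newmetric}
|\alpha|_{h'}^2=|\pi(\alpha,\,\cdot\,)|_h^2+\lambda\,|\alpha|_h^2 .
\end{equation}

Let $x\in U'$ lie in the half box. Put $\ell=|\vt(x)|^{1/2}$, so that $0<\ell\le C$, and introduce the rescaled co-ordinates
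\begin{equation}\label{rescale}
\hat u=u-u(x),\qquad\hat y=(y-y(x))/\ell .
\end{equation}
In these co-ordinates $\pi=\pi_0+\hat\vt(\hat y)$, where $\hat\vt^{ab}(\hat y)=\ell^{-2}\vt^{ab}(y(x)+\ell\hat y)$. One has $|\hat\vt(0)|=1$. The first derivatives of $\hat\vt$ at $0$ are bounded by (\ref{glaeser}), and those of order $k\ge2$ are $O(\ell^{k-2})$. So on a ball of uniform radius in $(\hat u,\hat y)$ the tensor $\hat\vt$ is bounded with all derivatives, and $|\hat\vt|\ge\frac12$. This ball lies in $U'$.

The components of $\ell^{-2}\pi^{j+1}$ in the frame $\partial_u,\partial_y$ are polynomials in $\ell^2$ and the $\hat\vt^{ab}$. Therefore $\lambda/\ell^2$ and its inverse are bounded with all derivatives on the ball. For $\alpha=a\,d\hat u+b\,d\hat y$, eq.\ (\ref{newmetric}) reads
\[
|\alpha|^2_{h'}=\big|(a\pi_0)\,\partial_u+\ell\,(b\hat\vt)\,\partial_y\big|_h^2+\frac\lambda{\ell^2}\,\big|\ell a\,du+b\,dy\big|_h^2 .
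\]
The coefficients of this quadratic form are bounded with all derivatives. The first term is at least $c|a|^2$, and the second is at least $c|b|^2$. Since $\ell\le C$, any $h$-bounded function, in particular $\tau$, remains bounded with all derivatives in $(\hat u,\hat y)$. Thus the charts (\ref{rescale}) satisfy Definition~\ref{defunif} for $h'$. This proves the first claim, and the second one apart from the taming map.

Each splitting box carries its flat connection. Since (\ref{rescale}) is affine, the Christoffel symbols of this connection vanish in the rescaled charts as well. It is therefore both $h$-bounded and $h'$-bounded on the half box, uniformly in the box. By (\ref{split}), it preserves $\pi$ on any open set where $\vt=0$. The box also carries the taming map $J_0\oplus J^y$, where $J_0$ is the standard complex structure for $\pi_0$. Its matrix is unchanged by (\ref{rescale}), so it is $h'$-bounded.

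Choose an $h$-bounded partition of unity subordinate to half boxes. It is also $h'$-bounded. Use it to average the flat connections, and likewise the taming maps. The averages have all the remaining properties. \enp

A leaf of a Poisson manifold $N$ is called regular if the rank of $\pi$ is constant near one, and hence each, of its points. The union of the regular leaves is open and dense. Let $N_\hbar$ be the union of the regular leaves $(L,\omega_L)$ which satisfy the Bohr--Sommerfeld rule
\begin{equation}\label{BS}
\frac1{2\pi\hbar}\int_S\omega_L+\frac12\langle c_1(TL),S\rangle\in\Z\qquad\text{for all }S\in\pi_2(L).
\end{equation}

\begin{Theorem}\label{uniform}
Let $(N,h,\tau)$ be uniform. Let $\pi$ be a bounded Poisson tensor with a bounded taming map, and let $\nabla$ be a bounded torsion-free connection. Let $\B$ be the algebra of bounded smooth functions supported in some set $\{\tau\le R\}$. Then there are linear maps $\q$, $0<\hbar\le1$, from $\B$ to bounded operators on Hilbert spaces, which satisfy (\ref{real}) and (\ref{exp}) for $\star_\nabla$, as well as
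\begin{equation}\label{twosided}
\sup_{N_\hbar}|f|-o(1)\le\|\q(f)\|\le\|f\|_\infty+o(1).
\end{equation}
\end{Theorem}

Start with $U_0=N$ and $h_0=h$, and apply Lemma~\ref{step} for $j=0,1,\dots$ in turn. This gives uniform metrics $h_j$ on the open sets $U_j=\{\operatorname{rank}\pi\ge2j\}$, of which only finitely many are non-empty, and connections $\nabla_j$ on $U_j$. Put $\nabla_{-1}=\nabla$.

On $U_j$ the tensor $\pi$ and \emph{both} connections $\nabla_{j-1}$ and $\nabla_j$ are $h_j$-bounded. By Lemma~\ref{change} there is an $h_j$-bounded equivalence $T_j$ from $\star_{\nabla_{j-1}}$ to $\star_{\nabla_j}$ on $U_j$. For $f\in\B[[\hbar]]$ define
\[
f_{-1}=f,\qquad f_j=T_j(f_{j-1}|_{U_j}).
\]
By Lemma~\ref{step}.1 and induction, $f_j$ is $h_j$-bounded. The map $f\mapsto f_j$ is a $\C[[\hbar]]$-linear $^*$-homomorphism which does not increase supports, and $f_j=f+O(\hbar)$.

The regular leaves of dimension $2j$ fill the interior of $U_j\setminus U_{j+1}$. Let $X_j$ be the disjoint union of their universal covers, with the metric induced by $h_j$ and the pull-back of $\tau$. In a splitting box centred at a point of such a leaf one has $\vt(0)=0$, so that the slice $y=0$ is open in the leaf. The lifts of these slices are charts which show that $X_j$ is uniform. They also show that the symplectic form, its inverse, the connection induced by $\nabla_j$, and the pull-back of $f_j$ are all bounded on $X_j$.

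By Lemma~\ref{step}.4 and Lemma~\ref{restrict}, pull-back to $X_j$ is a homomorphism of star products. Compose it with the map $\sigma$ of Proposition~\ref{fedosov}. We obtain a $\C[[\hbar]]$-linear $^*$-homomorphism $\sigma_j$ from $(\B[[\hbar]],\star_\nabla)$ to the bounded flat sections over $X_j$. It maps series supported in a set $\{\tau\le R\}$ to symbols, and for $f\in\B$ the function $\sigma_j(f)_0$ is the pull-back of $f$. By the Hurewicz theorem, $(X_j)_\hbar$ consists precisely of the covers of the leaves satisfying (\ref{BS}).

Now put $\mathcal Q'_\hbar(f)=\bigoplus_j\Op(\sigma_j(f))$. Proposition~\ref{coh} gives (\ref{exp}) and the first inequality in (\ref{twosided}), and it gives linearity and (\ref{real}) up to $O(\hbar^\infty)$. To make the last two exact, choose a linear basis of $\B$ consisting of real functions. Define $\q$ on this basis as the self-adjoint part of $\mathcal Q'_\hbar$, and extend linearly. Then $\|\q(f)-\mathcal Q'_\hbar(f)\|=O(\hbar^\infty)$ for each $f$, so the other properties persist.

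It remains to prove the upper bound. Let $c>\|f\|_\infty$, and put $g=(c^2-|f|^2)^{1/2}-c$. This is a real element of $\B$ with $f^*f+g^2+2cg=0$. By (\ref{real}) and (\ref{exp}),
\[
\q(f)^*\q(f)+(\q(g)+c)^2=c^2+O(\hbar).
\]
Hence $\|\q(f)\|^2\le c^2+O(\hbar)$. \enp

We come to the main result. Let a Lie group $G$ act properly on a second countable Poisson manifold $N$, preserving the bracket. The action need not be free or Hamiltonian, and $G$ may be trivial. Let $C_c^\infty(N/G)$ be the algebra of invariant smooth functions on $N$ whose support is compact modulo $G$. It is a Poisson algebra, dense in $C_0(N/G)$. Invariant torsion-free connections $\nabla$ exist, and for any of them (K1) shows that $\star_\nabla$ restricts to a Hermitian star product on $C_c^\infty(N/G)$.

\begin{Theorem}\label{main}
Let $N$ be tame. Suppose that every non-empty $G$-invariant open subset of $N$ meets $N_\hbar$ for all sufficiently small $\hbar\in I\setminus\{0\}$. Then, for every invariant torsion-free connection $\nabla$, Kontsevich's star product $\star_\nabla$ on $C_c^\infty(N/G)$ has a realization on $I$. It is thus the expansion in norm, to all orders, of a strict quantization of $N/G$.

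If $\pi_2(L)=0$ for every regular leaf $L$ of $N$, this holds for every $I$.
\end{Theorem}

Since the action is proper, there are an invariant metric $h$ and an invariant smooth function $\tau\ge0$ which is proper on $N/G$. Averaging over $G$ with a cut-off function, and using the convexity of (\ref{tame}), we obtain an invariant taming map. Each set $\{\tau\le R\}$ is the union of the translates of a compact set. Hence $(N,h,\tau)$ is uniform, and all invariant tensors and connections are bounded. In particular, $C_c^\infty(N/G)\subset\B$.

Theorem~\ref{uniform} now gives (\ref{real}) and (\ref{exp}). The hypothesis on $N_\hbar$, applied to the sets $\{|f|>\|f\|_\infty-\delta\}$, turns (\ref{twosided}) into (\ref{norm}). Proposition~\ref{strict} provides the continuous field. If the regular leaves have trivial $\pi_2$, then $N_\hbar$ is dense for all $\hbar$. \enp

Here are some cases in which the theorems apply for every choice of $I$.
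\begin{enumerate}
\item \emph{Singular holomorphic foliations.} Let $V:\mathcal T\to T^{1,0}N$ be a non-zero holomorphic map from a Hermitian line bundle on a connected complex manifold. It defines a foliation by curves, with arbitrary singularities. The tensor $\pi=iV(s)\wedge\overline{V(s)}$, where $|s|=1$, is Poisson and semidefinite of type $(1,1)$, hence tame. Theorem~\ref{main} applies whenever no leaf is a sphere.
\item \emph{Non-integrable Poisson manifolds.} Let $N=S^2\times\R$, where the leaf over $t$ has area $1+t^2$. The leaves satisfying (\ref{BS}) become dense as $\hbar\to0$, although $N$ has no symplectic groupoid \cite{CrF}.
\item \emph{Reduced phase spaces.} One may take for $N$ any symplectic manifold with $\pi_2(N)=0$, with any proper symplectic action; the quotient may be singular. For example, let $S$ be a contractible Poisson transversal in the dual $\g^*$ of any real Lie algebra, such as $\g^*$ itself or a Slodowy slice. Then $G\times S\subset T^*G$ is symplectic, has trivial $\pi_2$, and has quotient $S$. So every Lie algebra occurs as an isotropy algebra in the spaces covered by Theorem~\ref{main}.
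\item \emph{Logarithmic singularities.} Let $Z$ be a closed embedded hypersurface in a manifold $M$, and let $E$ be the bundle of vector fields tangent to $Z$. Suppose that $\pi$ is a section of $\Lambda^2E$ and that (\ref{tame}) holds for a smooth endomorphism of $E^*$, as it does for log symplectic structures. Give $N=M\setminus Z$ a metric coming from $E$. Let $\tau$ be proper on $M$, and let $\nabla$ be a torsion-free connection on $M$ for which $Z$ is totally geodesic. If $x$ is a local equation for $Z$, the substitution $x=x_0(1+\hat x)$ gives uniform charts in which all the data are bounded. If the leaves in $N$ have trivial $\pi_2$, Theorem~\ref{uniform} yields a realization of $\star_\nabla$ on all of $C_c^\infty(M)$.
\end{enumerate}

We close with what has not been proved. The maps $\q$ are not claimed to be positive or injective, and (\ref{BS}) is used only as a sufficient condition. More importantly, (\ref{glaeser}) forces the isotropy Lie algebras of a tame Poisson manifold to be abelian. Non-abelian isotropy is reached here only through quotients and logarithmic metrics. For a general Poisson manifold whose regular leaves approach, say, a singular point with isotropy $\mathfrak{sl}(2,\R)$, the realization of Kontsevich's product is left open by this paper.

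\end{document}
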